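\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{fact}[lem]{Fact}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem{ex}[lem]{Example}
\newtheorem{rmk}[lem]{Remark}
\newtheorem{question}[lem]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\RP}{\mathbf{RP}}
\newcommand{\Ein}{\mathbf{Ein}}
\renewcommand{\S}{\mathbf S}
\renewcommand{\H}{\mathbf H}
\renewcommand{\P}{\mathbf P}
\newcommand{\PO}{\operatorname{PO}}
\newcommand{\Sp}{\operatorname{Sp}}
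\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Gcal}{\mathcal G}
\newcommand{\Tcal}{\mathcal T}

\title[Conformally flat Lorentzian metrics on hyperbolic 3-manifolds]{Conformally flat Lorentzian metrics\\ on closed hyperbolic 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct conformally flat Lorentzian metrics on closed hyperbolic 3-manifolds. The examples are quotients of dense domains of the Einstein universe by free Anosov subgroups of $\PO(2,3)$, of any rank at least two, and they form infinitely many commensurability classes. Lorentzian Schottky groups cannot be used for this purpose, since their quotients are toroidal. We prove a hyperbolization criterion for general free Anosov subgroups, expressed by the sign of a cross-ratio on the limit set, and we build groups that satisfy it. In our examples, almost every lightlike geodesic is closed and Markowitz's pseudodistance vanishes. The method also uniformizes closed hyperbolic 3-manifolds in contact projective geometry.
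\end{abstract}

\maketitle

\section{Introduction}

In Riemannian signature, hyperbolic manifolds are the basic examples of closed conformally flat manifolds. They also occur in geometries where their presence is far from obvious: for instance, Schwartz found a closed hyperbolic 3-manifold with a spherical CR structure \cite{Sch}. Here and below, a closed manifold is \emph{hyperbolic} if it admits a Riemannian metric of curvature $-1$.

This paper concerns closed conformally flat \emph{Lorentzian} 3-manifolds. They are locally modeled on the Einstein universe $\Ein^{1,2}$, with its conformal group $\PO(2,3)$. Every closed 3-manifold has a Lorentzian metric, and one would like to know what conformal flatness imposes on the topology.

The available classification results all give a very restricted topology. In constant curvature, the manifold is finitely covered by a torus bundle or a circle bundle \cite{Car,FG,Kli,KR}. For unipotent holonomy, it is finitely covered by $\S^1\times\S^2$ or a nilmanifold \cite{LM}. Using Markowitz's pseudodistance \cite{Mar}, Chalumeau and Galiay showed that it is finitely covered by the product of a circle and a surface if its developing image is bounded in Minkowski space \cite{CG}. Chalumeau extended this to developing images in a half-space with spacelike boundary \cite{Cha}. On the side of constructions, Frances introduced Lorentzian Kleinian and Schottky groups \cite{Fra}, whose limit sets are unions of lightlike geodesics, or \emph{photons}. A Schottky quotient is obtained by removing disjoint tubes around finitely many photons and gluing their boundaries in pairs. These boundaries have Euler characteristic zero and remain incompressible, so the quotient is never hyperbolic, see Remark~\ref{rmk_schottky}. To our knowledge, the following question has remained open.

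\begin{question}\label{question_main}
Is there a closed hyperbolic 3-manifold carrying a conformally flat Lorentzian metric?
\end{question}

We show that there are many, and that they can be found among quotients of domains of $\Ein^{1,2}$.

\begin{theorem}\label{thm_A}
For every $r\geq 2$, there exist a free subgroup $\Gamma\subset\PO(2,3)$ of rank $r$ and a dense domain $\Omega\subset\Ein^{1,2}$, on which $\Gamma$ acts freely and properly discontinuously, such that $M=\Omega/\Gamma$ is a closed hyperbolic 3-manifold.

For $r=3\ell$, one can require that the invariant trace field of the orientation cover of $M$ contains $\cos(2\pi/\ell)$. In particular, closed orientable hyperbolic 3-manifolds with a conformally flat Lorentzian metric form infinitely many commensurability classes.
\end{theorem}

This settles the last of Thurston's eight geometries.

\begin{corollary}\label{cor_B}
Every Thurston geometry other than $\S^3$ has a closed manifold that carries a conformally flat Lorentzian metric, and $\S^3$ has none. Moreover, every closed connected oriented 3-manifold receives a degree one map from a closed connected conformally flat Lorentzian manifold.
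\end{corollary}

\subsection{A hyperbolization criterion}
We identify $\Ein^{1,2}$ with the space of Lagrangian planes of a real symplectic vector space $(V,\omega)$ of dimension four. Each $u\in\P(V)$ defines a photon $\Delta_u$, made of the Lagrangians that contain $u$. A free subgroup $\Gamma\subset\Sp(V)$ that is Anosov (see Section~\ref{section_anosov}) has a limit set $\Lambda\subset\P(V)$, and it acts properly and cocompactly on
$$\Omega=\Ein^{1,2}\setminus\bigcup_{u\in\Lambda}\Delta_u.$$
We read the topology of the quotient from the sign of the cross-ratio
$$[u,u';v,v']=\frac{\omega(u,v)\,\omega(u',v')}{\omega(u,v')\,\omega(u',v)}.$$

\begin{definition*}
Two disjoint subsets $A,B\subset\Lambda$ are \emph{linked} if $[u,u';v,v']<0$ for some $u,u'\in A$ and $v,v'\in B$.
\end{definition*}

\begin{theorem}\label{thm_C}
Let $\Gamma\subset\Sp(V)$ be a non-abelian free Anosov subgroup. Assume the following.
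\begin{enumerate}
\item[(L1)] Whenever $\Lambda$ is partitioned into two nonempty closed subsets, these subsets are linked.
\item[(L2)] For all vectors $p,q$ representing distinct points of $\Lambda$, the two subsets of $\Lambda$ on which $\omega(p,\cdot)\,\omega(q,\cdot)$ is positive and negative, respectively, are linked.
\end{enumerate}
Then $\Omega/\Gamma$ is a closed hyperbolic 3-manifold.
\end{theorem}

Condition (L1) requires the limit photons to be entangled at every scale. This conflicts with the usual construction of free Anosov groups by large powers of generic elements, which sorts the photons into disjoint thin tubes. We use instead the quotients of four diagonal matrices, placed at the vertices of a large tilted square in the Cartan subalgebra. These quotients are all strongly proximal, but their attracting photons meet in pairs. The bundles of limit photons are then forced to pass through one another.

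The use of linking numbers is related to the study of finite great circle links in $\S^3$, see Walsh \cite{Wal}. Condition (L1) is an infinite analog of primeness for the split decomposition of graphs \cite{Cun}. The Anosov property is checked with invariant multicones, as in \cite{ABY,BPS}.

\subsection{Lightlike geodesics and Markowitz's pseudodistance}
The rigidity results of \cite{CG,Cha} rest on the non-degeneracy of the Markowitz pseudodistance $\delta_M$. Our manifolds lie at the opposite extreme.

\begin{theorem}\label{thm_D}
The manifolds $M$ of Theorem~\ref{thm_A} can be chosen so that an open set of full measure of lightlike directions is tangent to closed geodesics, and so that $\delta_M\equiv0$.
\end{theorem}

\subsection{An application to projective geometry}
The group $\PO(2,3)$ also acts on the space of photons $\P(V)=\RP^3$, as the group of projective transformations preserving the standard contact structure. Exchanging points and photons in the proof gives the following.

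\begin{theorem}\label{thm_E}
For every $r\geq2$, there is a closed hyperbolic 3-manifold that is the quotient of a dense domain of $\RP^3$ by a free group of rank $r$ of contact projective transformations.
\end{theorem}

\subsection{Further directions}
Our construction does not start from a prescribed manifold, and it uses the linking of curves, which is specific to dimension three. It leaves open the following.

\begin{question}
Does every closed hyperbolic 3-manifold have a finite cover with a conformally flat Lorentzian metric? Does such a metric exist on some closed hyperbolic manifold of odd dimension at least five?
\end{question}

\subsection{Organization of the paper}
Section~\ref{section_prelim} collects the background. Theorem~\ref{thm_C} is proved in Section~\ref{section_criterion}, and groups satisfying its hypotheses are built in Section~\ref{section_construction}. The remaining statements are deduced in Section~\ref{section_proofs}.

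\section{Preliminaries}\label{section_prelim}

Homology is taken with coefficients in $\Z/2$ unless stated otherwise. We use the same letter for a nonzero vector and for its class in $\P(V)$.

\subsection{The Einstein universe and its photons}
We refer to \cite{Primer} for the following facts. The space $X$ of Lagrangian planes of $V$ is a model for $\Ein^{1,2}$, in which $\Sp(V)/\{\pm1\}$ is the identity component of $\PO(2,3)$. The photons are the circles $\Delta_u$, and $\Delta_u$ is disjoint from $\Delta_v$ exactly when $\omega(u,v)\neq0$. The space $\hat X$ of oriented Lagrangians is the orientation cover of $X$. It is conformally equivalent to $\S^1\times\S^2$, and $X=\hat X/\pm$. We denote preimages in $\hat X$ by a hat. Each $\hat\Delta_u$ is the graph of a unit-speed geodesic $\S^1\to\S^2$.

\begin{lem}\label{lem_photons}
The following properties hold.
\begin{enumerate}
\item Each photon generates $H_1(X)=\Z/2$, and its preimage in $\hat X$ is connected.
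\item The complement $X\setminus\Delta_u$ is an $\R^2$-bundle over the circle, and every photon disjoint from $\Delta_u$ is a section. The same holds for the preimages in $\hat X$.
\item If $\omega(u,v)\neq0$, then $Y_{uv}=X\setminus(\Delta_u\cup\Delta_v)$ is diffeomorphic to $\Sigma\times\R$, where $\Sigma$ is a closed surface with $\chi(\Sigma)=0$. Its ends correspond to the two photons, and $\hat Y_{uv}\simeq\mathbf T^2\times\R$.
\end{enumerate}
\end{lem}

\begin{proof}
The first projection of $\S^1\times\S^2$ induces a sphere bundle $X\to\S^1/\pm$, of which every photon is a section. This gives (1) and (2). Removing a section from a plane bundle over the circle gives (3).
\end{proof}

The next lemma gives the topological meaning of the cross-ratio.

\begin{lem}\label{lem_linking}
Let $(u_s)_{0\leq s\leq1}$ be a smooth path of nonzero vectors from $u$ to $u'$. Let $C$ be the singular annulus swept out by the photons $\Delta_{u_s}$, and let $\Delta_v,\Delta_{v'}$ be photons disjoint from $\Delta_u\cup\Delta_{u'}$.
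\begin{enumerate}
\item The intersection number $C\cdot\Delta_v$ is odd if and only if $\omega(u,v)\,\omega(u',v)<0$.
\item If $\Delta_u+\Delta_{u'}$ is null-homologous in $X\setminus(\Delta_v\cup\Delta_{v'})$, then $[u,u';v,v']>0$.
\end{enumerate}
\end{lem}

\begin{proof}
After perturbing the path, we may assume that it avoids $\R v$ and that $s\mapsto\omega(u_s,v)$ has simple zeros. Each zero $s$ gives exactly one intersection point, namely $L=\R u_s+\R v$, and there are no others. Let us check transversality. A tangent vector at $L$ is a linear map $\phi:L\to V/L$ with $\omega(\phi a,b)+\omega(a,\phi b)=0$ for all $a,b\in L$. The tangent lines of $\Delta_{u_s}$ and $\Delta_v$ are given by $\phi u_s=0$ and $\phi v=0$, so they are distinct. The linear form $\phi\mapsto\omega(\phi u_s,v)$ vanishes on both. On the derivative of $C$ with respect to $s$, it equals $\omega(\dot u_s,v)\neq0$. This proves (1).

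For (2), let $C'$ be a chain with boundary $\Delta_u+\Delta_{u'}$ that avoids $\Delta_v\cup\Delta_{v'}$. Since $\Delta_v+\Delta_{v'}$ is null-homologous in $X$, one has
$$0=(C+C')\cdot(\Delta_v+\Delta_{v'})=C\cdot\Delta_v+C\cdot\Delta_{v'}\pmod 2.$$
By (1), the numbers $\omega(u,v)\,\omega(u',v)$ and $\omega(u,v')\,\omega(u',v')$ have the same sign.
\end{proof}

\subsection{Anosov subgroups}\label{section_anosov}
Fix a Euclidean norm on $V$, and let $\sigma_1\geq\sigma_2\geq\cdots$ denote the singular values. A representation $\rho:F\to\Sp(V)$ of a finitely generated non-abelian free group is \emph{Anosov} if there are $c,c'>0$ such that
$$\sigma_2(\rho(\gamma))/\sigma_1(\rho(\gamma))\leq c'e^{-c|\gamma|}\quad\text{for all }\gamma\in F,$$
where $|\gamma|$ is the word length. By \cite{KLP,BPS}, this is equivalent to being Anosov with respect to the stabilizer of a line, in the sense of \cite{GW}. Such a representation is discrete and faithful, and we identify $F$ with its image $\Gamma$.

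Every $\gamma\neq1$ is proximal: it has an attracting point $\gamma^+\in\P(V)$ and a repelling hyperplane $(\gamma^-)^\perp$, where $\gamma^-=(\gamma^{-1})^+$ and orthogonality refers to $\omega$. There is a continuous equivariant \emph{boundary map} $\xi:\partial F\to\P(V)$ sending the attracting point of each $\gamma$ to $\gamma^+$. It satisfies $\omega(\xi(\eta),\xi(\eta'))\neq0$ for $\eta\neq\eta'$. Its image $\Lambda$ is therefore a Cantor set, and the \emph{limit photons} $\Delta_u$, for $u\in\Lambda$, are pairwise disjoint.

\begin{thm}[{\cite[Thm. 8.6]{GW}, see also \cite{Fra}}]\label{thm_GW}
The group $\Gamma$ acts properly discontinuously and cocompactly on the complement $\Omega\subset X$ of the union of the limit photons.
\end{thm}

The action is free, because $\Gamma$ is torsion-free. We also need the dynamics of a single element.

\begin{lem}\label{lem_dynamics}
Let $\gamma\in\Gamma\setminus\{1\}$ and let $Q\subset X\setminus\Delta_{\gamma^-}$ be compact. Then every neighborhood of $\Delta_{\gamma^+}$ contains $\gamma^kQ$ for all large $k$.
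\end{lem}

\begin{proof}
A maximal isotropic subspace that does not contain $\gamma^-$ is not contained in $(\gamma^-)^\perp$. By compactness, there is $\varepsilon>0$ such that, for every $L\in Q$, the line $\P(L)$ contains a point at distance at least $\varepsilon$ from this hyperplane. The images of these points under $\gamma^k$ converge uniformly to $\gamma^+$.
\end{proof}

\subsection{Three-manifolds}
Surfaces in 3-manifolds will be connected, embedded and two-sided. We use the loop and sphere theorems, together with two standard facts \cite{Hat}. First, a 3-manifold that has an irreducible cover is irreducible. Second, in an irreducible 3-manifold, a torus that is not $\pi_1$-injective either lies in a ball or bounds a solid torus.

\begin{thm}[Thurston]\label{thm_thurston}
Let $M$ be a closed irreducible aspherical 3-manifold, orientable or not, whose fundamental group surjects onto a non-abelian free group. If $M$ contains no $\pi_1$-injective torus or Klein bottle, then $M$ is hyperbolic.
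\end{thm}

\begin{proof}
The manifold $M$ is $\RP^2$-irreducible with positive first Betti number, so it is Haken. By the geometrization of Haken manifolds, it is hyperbolic or Seifert fibered, see \cite[Thm. 2.5]{Thu} and \cite[\S6]{Sco}. In the second case, the surjection kills the normal cyclic subgroup generated by a fiber, and then the torsion of the orbifold group of the base. Hence it factors through the fundamental group of the surface underlying the base. This surface therefore contains a two-sided simple closed curve of infinite order, disjoint from the singular locus. The preimage of that curve in $M$ is a $\pi_1$-injective torus or Klein bottle.
\end{proof}

\section{Hyperbolization of the quotient}\label{section_criterion}

Let $\Gamma$ be a non-abelian free Anosov subgroup and let $M=\Omega/\Gamma$. A torus or Klein bottle of $M$ will lift to $\Omega$ as a closed surface or as an annulus. Conditions (L1) and (L2) exclude these two cases, respectively.

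\begin{lem}\label{lem_irreducible}
The open sets $\Omega$ and $\hat\Omega$ are connected and dense. The manifold $M$ is irreducible and aspherical, and $\pi_1(M)$ surjects onto $\Gamma$.
\end{lem}

\begin{proof}
Fix $u\in\Lambda$ and consider the plane bundle $\hat X\setminus\hat\Delta_u\to\S^1$ of Lemma~\ref{lem_photons}. In each fiber, the complement of $\hat\Omega$ is closed, and it is a continuous injective image of $\Lambda\setminus\{u\}$. It is thus a countable union of Cantor sets, so it has topological dimension zero. Hence $\hat\Omega$ meets each fiber in a connected dense subset. It follows that $\hat\Omega$ and $\Omega$ are connected and dense, and that $\pi_1(M)$ surjects onto $\Gamma$.

A sphere in $\hat\Omega$ bounds a ball in $\hat X\setminus\hat\Delta_u\simeq\R^2\times\S^1$. This ball cannot contain a section, so it lies in $\hat\Omega$. Thus $\hat\Omega$ is irreducible. Being orientable and non-compact, it is aspherical. Both properties pass to $M$.
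\end{proof}

\subsection{Closed surfaces in the domain}

\begin{lem}\label{lem_torus}
Every $\pi_1$-injective torus $T\subset\hat\Omega$ separates $\hat\Delta_u$ from $\hat\Delta_v$ in $\hat X$, for some $u,v\in\Lambda$.
\end{lem}

\begin{proof}
Assume by contradiction that the circles $\hat\Delta_u$, for $u\in\Lambda$, all lie in one component of $\hat X\setminus T$. Fix $u\in\Lambda$ and let $\theta:\hat X\setminus\hat\Delta_u\to\S^1$ be the plane bundle. After a small isotopy, $\theta|_T$ is a Morse function with distinct critical values. Cut $T$ along a nonempty finite family of regular fibers that separate the critical values from one another. The pieces are discs, annuli and pairs of pants. Since $T$ has genus one, some cutting curve $c$ does not separate $T$.

The curve $c$ is essential in $\hat\Omega$, so the disc that it bounds in its fiber meets $\hat\Delta_v$ for some $v\in\Lambda$. Since $\hat\Delta_v$ is a section, $c$ is essential in $\hat Y_{uv}\simeq\mathbf T^2\times\R$. In particular, $T$ does not lie in a ball of $\hat Y_{uv}$.

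A $\pi_1$-injective torus of $\mathbf T^2\times\R$ is nonzero in integral homology, hence separates the two ends. So $T$ is not $\pi_1$-injective in $\hat Y_{uv}$, and it bounds a solid torus $W\subset\hat Y_{uv}$. The interior of $W$ is a component of $\hat X\setminus T$ that does not contain $\hat\Delta_u$. By our assumption, $W\subset\hat\Omega$. This contradicts the $\pi_1$-injectivity of $T$.
\end{proof}

\begin{prop}\label{prop_closed}
If \emph{(L1)} holds, then $\Omega$ contains no $\pi_1$-injective torus or Klein bottle.
\end{prop}

\begin{proof}
Let $S$ be such a surface. By Poincar\'e duality, the nonzero class of $H_2(X)=\Z/2$ has odd intersection with every photon. Since $S$ avoids the limit photons, it is null-homologous, and it cuts $X$ into two compact connected submanifolds $N$ and $N'$. Let
$$A=\{u\in\Lambda\mid\Delta_u\subset N\},\qquad B=\{u\in\Lambda\mid\Delta_u\subset N'\}.$$
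These closed sets partition $\Lambda$. If one of them were empty, then any two limit photons could be joined by an arc avoiding $S$. Their preimages, which are connected, would all lie in one component of $\hat X\setminus\hat S$. A component of $\hat S$ is a $\pi_1$-injective torus of $\hat\Omega$, so this would contradict Lemma~\ref{lem_torus}. Hence $A$ and $B$ are nonempty.

Each of $N$ and $N'$ avoids a photon, so $H_2(N)\oplus H_2(N')\to H_2(X)$ is zero. The Mayer--Vietoris sequence becomes
$$0\to H_2(X)\to H_1(S)\to H_1(N)\oplus H_1(N')\to H_1(X)\to0.$$
As $H_1(S)$ has dimension two, so does $H_1(N)\oplus H_1(N')$. Each summand surjects onto $H_1(X)$, because each side contains a photon. Therefore $H_1(N)\to H_1(X)$ is an isomorphism, and $\Delta_u+\Delta_{u'}$ is null-homologous in $N$ for all $u,u'\in A$. By Lemma~\ref{lem_linking}, the sets $A$ and $B$ are not linked, contradicting (L1).
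\end{proof}

\begin{rmk}\label{rmk_schottky}
For a Schottky group, the boundary of a defining tube separates two limit photons $\Delta_u$ and $\Delta_v$. Its preimage in $\hat X$ is a torus that separates the ends of $\hat Y_{uv}$. It is therefore $\pi_1$-injective in $\hat Y_{uv}$, hence in $\hat\Omega$, and $\pi_1(M)$ contains $\Z^2$. In particular, a group satisfying (L1) has no Schottky subgroup of finite index.
\end{rmk}

\subsection{Invariant annuli}

\begin{prop}\label{prop_annulus}
Assume \emph{(L2)} and let $\gamma\in\Gamma\setminus\{1\}$. Then $\Omega$ contains no $\pi_1$-injective $\gamma$-invariant open annulus $S$ such that $S/\langle\gamma\rangle$ is a two-sided torus of $\Omega/\langle\gamma\rangle$.
\end{prop}

\begin{proof}
Let $S$ be such an annulus. Let $p,q$ be vectors representing $\gamma^+,\gamma^-$, and let $Y=Y_{pq}\simeq\Sigma\times\R$. By Lemma~\ref{lem_dynamics}, the group $\langle\gamma\rangle$ acts freely and properly on $Y$, and $S$ is a properly embedded annulus joining the two ends of $Y$.

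\smallskip
\emph{\textbf{Step 1:} the annulus $S$ is $\pi_1$-injective in $Y$.} Otherwise, the torus $S/\langle\gamma\rangle$ is not $\pi_1$-injective in the irreducible manifold $Y/\langle\gamma\rangle$. It does not lie in a ball, since its fundamental group surjects onto $\langle\gamma\rangle$. Hence it bounds a solid torus, whose preimage $W\subset Y$ is the product of a disc and a line, with $\partial W=S$. Photons are nonzero in $H_1(X)$, so $W$ contains none. Since the limit photons avoid $\partial W$, we get $W\subset\Omega$. This contradicts the $\pi_1$-injectivity of $S$ in $\Omega$.

\smallskip
\emph{\textbf{Step 2:} the annulus $S$ separates $Y$.} Let $A$ and $B$ be the subsets of $\Lambda$ on which $\omega(p,\cdot)\,\omega(q,\cdot)$ is positive and negative, respectively. They are nonempty by (L2). Consider two linear forms on $H_1(Y)\simeq(\Z/2)^2$: the map to $H_1(X)$, and the intersection number with the annulus $C$ associated to a path from $p$ to $q$. By Lemma~\ref{lem_linking}, their values on $\Delta_u$ are $(1,0)$ for $u\in A$, and $(1,1)$ for $u\in B$. These two forms are therefore coordinates on $H_1(Y)$. So all photons of $A$ have the same class $a$, all photons of $B$ have the same class $b$, and $(a,b)$ is a basis. Since these photons avoid $S$, every loop of $Y$ has even intersection number with $S$. Hence $S$ cuts $Y$ into two connected submanifolds $N$ and $N'$.

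\smallskip
\emph{\textbf{Step 3:} the sets $A$ and $B$ are not linked.} A line of $S$ joining its two ends has odd intersection number with $\Sigma\times\{0\}$. Thus the Mayer--Vietoris map $H_2(Y)\to H_1(S)=\Z/2$ is onto, and the inclusions induce an isomorphism
$$H_1(N)\oplus H_1(N')\simeq H_1(Y).$$
By Step 1 and van Kampen's theorem, $\pi_1(N)$ and $\pi_1(N')$ are nontrivial subgroups of $\pi_1(\Sigma)$. Since $\chi(\Sigma)=0$, any such subgroup surjects onto $\Z$. So both summands are nonzero, hence of dimension one. Each limit photon of $Y$ lies in $N$ or in $N'$, and its class generates the corresponding summand. Up to exchanging $N$ and $N'$, all photons of $A$ therefore lie in $N$, and all photons of $B$ lie in $N'$. For $u,u'\in A$, the cycle $\Delta_u+\Delta_{u'}$ is null-homologous in $N$. By Lemma~\ref{lem_linking}, the sets $A$ and $B$ are not linked, contradicting (L2).
\end{proof}

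\begin{proof}[Proof of Theorem~\ref{thm_C}]
By Lemma~\ref{lem_irreducible} and Theorem~\ref{thm_thurston}, it is enough to exclude a $\pi_1$-injective torus or Klein bottle $S_0\subset M$. A component $S$ of its preimage is $\pi_1$-injective in $\Omega$. The stabilizer of $S$ is the image of $\pi_1(S_0)$ in the free group $\Gamma$, so it is trivial or infinite cyclic. In the first case $S\simeq S_0$, contradicting Proposition~\ref{prop_closed}. In the second case, $S$ is an open annulus and its quotient by the square of a generator is a torus, contradicting Proposition~\ref{prop_annulus}.
\end{proof}

\section{Free groups with linked limit sets}\label{section_construction}

\subsection{A tilted square}
Fix a basis $e_{\pm1},e_{\pm2}$ of $V$ such that $\omega(e_\alpha,e_\beta)\neq0$ exactly when $\alpha=-\beta$. For $(a,b)\in\R^2$, let $d(a,b)\in\Sp(V)$ be the map that multiplies $e_{\pm1}$ by $\exp(\pm a)$ and $e_{\pm2}$ by $\exp(\pm b)$. Consider the four points
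$$P_1=(-1,2),\qquad P_2=(2,1),\qquad P_3=(-2,-1),\qquad P_4=(1,-2).$$
For $n\neq m$, the largest eigenvalue of $d(P_m-P_n)$ is simple. The following table gives $P_m-P_n$ and the corresponding eigenvector $e_{\alpha(n,m)}$.
$$
\begin{array}{c|cccc}
 & m=1 & m=2 & m=3 & m=4\\ \hline
n=1 & & (3,-1),\ e_1 & (-1,-3),\ e_{-2} & (2,-4),\ e_{-2}\\
n=2 & (-3,1),\ e_{-1} & & (-4,-2),\ e_{-1} & (-1,-3),\ e_{-2}\\
n=3 & (1,3),\ e_2 & (4,2),\ e_1 & & (3,-1),\ e_1\\
n=4 & (-2,4),\ e_2 & (1,3),\ e_2 & (-3,1),\ e_{-1} &
\end{array}
$$
One has $\alpha(m,n)=-\alpha(n,m)$. Row $n$ contains exactly two basis vectors, and they span an isotropic plane. One of them, denoted $e^x_n$, occurs when $|n-m|=1$. The other, denoted $e^y_n$, occurs when $|n-m|>1$.

Given distinct $n,m,m'\in\{1,2,3,4\}$, we say that $n$ \emph{distinguishes} $m$ and $m'$ if $\alpha(n,m)\neq\alpha(n,m')$.

\begin{fact}\label{fact_prime}
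If $J\subset\{1,2,3,4\}$ has two or three elements, then some $n\notin J$ distinguishes two elements of $J$.
\end{fact}

\begin{proof}
If $|J|=3$, this holds because each row contains two different vectors. The pair $\{2,3\}$ is distinguished by $1$, and so is $\{2,4\}$. The pairs $\{1,4\}$ and $\{3,4\}$ are distinguished by $2$, the pair $\{1,2\}$ by $3$, and the pair $\{1,3\}$ by $4$.
\end{proof}

\subsection{The representations}
Let $\Gcal$ be a finite connected bipartite graph, possibly with multiple edges. We assume that its \emph{black} vertices have valence four and that its \emph{white} vertices have valence at least two. Its fundamental group is then non-abelian and free. At each black vertex, number the edges from $1$ to $4$, and write $n(i)$ for the number of the edge $i$.

For each edge $i$, choose a basis $(x_i,y_i)$ of an isotropic plane. We require that for distinct edges $i$ and $k$, the four pairings between $x_i,y_i$ and $x_k,y_k$ are nonzero, and that
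\begin{equation}\label{eq_frames}
[x_i,y_i;x_k,y_k]<0.
\end{equation}

\begin{ex}\label{ex_frames}
Such bases exist for any number of edges. Take $V=\C^2$ with the symplectic form
$$\omega(z,z')=\Im\big(\bar z_1z_1'+\bar z_1z_2'+\bar z_2z_1'-\bar z_2z_2'\big).$$
Let $x_i=(\zeta_i,0)$ and $y_i=(0,\zeta_i)$, where the $\zeta_i$ are unit complex numbers that are distinct up to sign. For all $i$ and $k$, one has
$$\omega(x_i,x_k)=\omega(x_i,y_k)=\omega(y_i,x_k)=-\omega(y_i,y_k)=\Im(\bar\zeta_i\zeta_k).$$
Hence $\omega(x_i,y_i)=0$, and the cross-ratio in (\ref{eq_frames}) equals $-1$.
\end{ex}

By Witt's theorem, we can choose $h_i\in\Sp(V)$ sending $e^x_{n(i)}$ to $x_i$ and $e^y_{n(i)}$ to $y_i$. A \emph{turn} is an ordered pair $(i,j)$ of distinct edges with the same black endpoint. It has \emph{type $x$} if $|n(i)-n(j)|=1$, and \emph{type $y$} otherwise. We set $z_{ij}=x_i$ or $z_{ij}=y_i$ according to the type. Given a parameter $t>0$, let
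$$g_{ij}=h_i\,d\big(t(P_{n(j)}-P_{n(i)})\big)\,h_j^{-1}.$$
With the convention $g_{ii}=1$, one has $g_{ij}g_{jk}=g_{ik}$ for edges $i,j,k$ at a black vertex.

A reduced path between white vertices is a sequence of turns $(i_1,j_1),\dots,(i_s,j_s)$, where $j_a$ and $i_{a+1}$ are distinct edges with the same white endpoint. Its \emph{holonomy} is $g_{i_1j_1}\cdots g_{i_sj_s}$. By the previous relation, holonomy is multiplicative under concatenation followed by reduction. After choosing a white base vertex, we obtain a representation
$$\rho_t:\pi_1(\Gcal)\to\Sp(V).$$

\subsection{The Anosov property}
Let $E$ be the number of edges of $\Gcal$, and let $\kappa=1/(4E)$. Choose small closed balls $U(x_i)$ and $U(y_i)$ in $\P(V)$, centered at $x_i$ and $y_i$. We take them so small that the requirements of (\ref{eq_frames}), including the non-vanishing of the pairings, persist when the four points move in their balls.

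The table shows that, as $t\to\infty$, a scalar multiple of $g_{ij}$ converges to the rank one map
$$v\longmapsto\omega(z_{ji},v)\,z_{ij}.$$
Let $z\in\{x_k,y_k\}$ with $k\neq j$. The kernel of this map avoids $U(z)$, so $g_{ij}$ converges on $U(z)$, in the $C^1$ topology, to the constant map $z_{ij}$. From now on, we fix $t$ so large that for all such $i,j$ and $z$,
\begin{equation}\label{eq_pingpong}
g_{ij}\,U(z)\subset\operatorname{int}U(z_{ij})\quad\text{and}\quad g_{ij}\text{ is $\kappa$-Lipschitz on }U(z).
\end{equation}

Let $\Tcal$ be the universal covering tree of $\Gcal$, with base vertex $w_0$. Its edges inherit numbers and its turns inherit types. Its space of ends $\partial\Tcal$ is the boundary of $\pi_1(\Gcal)$. For a white vertex $w$ of $\Tcal$, let $g_w$ be the holonomy of the path from $w_0$ to $w$.

\begin{prop}\label{prop_anosov}
The representation $\rho_t$ is Anosov, and its limit set $\Lambda$ has zero one-dimensional Hausdorff measure. If the ray from a white vertex $w$ to an end $\eta$ begins with a lift of the turn $(i,j)$, then
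\begin{equation}\label{eq_position}
g_w^{-1}\xi(\eta)\in U(z_{ij}).
\end{equation}
\end{prop}

\begin{proof}
Let $g$ be the holonomy of a reduced path with $s$ turns. By (\ref{eq_pingpong}), it is $\kappa^s$-Lipschitz on one of the balls. On the other hand, the differential of $g$ at any point of $\P(V)$ has norm at least $\sigma_2(g)/\sigma_1(g)$. Indeed, at a unit vector $v$ this norm is $\Vert\pi g\Vert/\Vert gv\Vert$, where $\pi$ is the Euclidean orthogonal projection with kernel $\R gv$, and one has $\Vert\pi g\Vert\geq\sigma_2(g)$. Thus $\sigma_2(g)/\sigma_1(g)\leq\kappa^s$. For loops, $s$ is comparable to the word length, so $\rho_t$ is Anosov.

Let $(i_1,j_1),(i_2,j_2),\dots$ be the turns of the ray from $w$ to $\eta$. By (\ref{eq_pingpong}), the compact sets
\begin{equation}\label{eq_nested}
g_{i_1j_1}\cdots g_{i_sj_s}\,U(z_{i_{s+1}j_{s+1}}),\qquad s\geq0,
\end{equation}
are nested and have diameter $O(\kappa^s)$. Their intersection is a point $\xi_w(\eta)$, which depends continuously on $\eta$. Two rays with the same end eventually coincide, so $g_w\xi_w(\eta)=\xi_{w_0}(\eta)$.

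Let $\eta$ be the attracting end of some $\gamma\neq1$, and take $w$ on the axis of $\gamma$. Then $g_w^{-1}\rho_t(\gamma)g_w$ is the holonomy of the path from $w$ to $\gamma w$. It contracts $U(z_{i_1j_1})$ into its interior, with fixed point $\xi_w(\eta)$. So $\xi_{w_0}(\eta)$ is the attracting point of $\rho_t(\gamma)$. By density of such ends, $\xi_{w_0}$ is the boundary map $\xi$, and (\ref{eq_position}) follows.

Finally, $\Gcal$ has $3E$ turns, so $\Lambda$ is covered by at most $(3E)^{s+1}$ sets of the form (\ref{eq_nested}). The sum of their diameters is $O((3/4)^s)$.
\end{proof}

\subsection{The linking conditions}
We identify $\partial\Tcal$ with $\Lambda$ by means of $\xi$. Let $e$ be an edge of $\Tcal$ with white endpoint $w$. We denote by $S_e^x$ (resp. $S_e^y$) the set of ends whose ray from $w$ begins with the edge $e$ and with a turn of type $x$ (resp. $y$). Both sets are nonempty. If $f\neq e$ is another edge at $w$, then $e$ and $f$ project to distinct edges of $\Gcal$. By (\ref{eq_position}), the choice of the balls and the invariance of the cross-ratio, we get
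\begin{equation}\label{eq_sign}
[u,u';v,v']<0\quad\text{for all }(u,u',v,v')\in S_e^x\times S_e^y\times S_f^x\times S_f^y.
\end{equation}
The sign of the cross-ratio does not change if we exchange $u$ with $u'$, or the pair $(u,u')$ with the pair $(v,v')$.

A black vertex of $\Tcal$ divides $\Lambda$ into four \emph{branches} $Z_1,\dots,Z_4$, according to the number of the edge by which a ray leaves this vertex.

\begin{lem}\label{lem_branches}
Consider the branches at a black vertex, and assume that $n$ distinguishes $m$ and $m'$. Let $e$ be the edge numbered $n$, and let $u\in Z_m$ and $u'\in Z_{m'}$. Then one of $u,u'$ lies in $S_e^x$ and the other lies in $S_e^y$. Moreover, there are $v,v'\in Z_n$ with $[u,u';v,v']<0$.
\end{lem}

\begin{proof}
The first assertion restates the definition. The white endpoint of $e$ belongs to another edge $f$, and $S_f^x\cup S_f^y\subset Z_n$. The second assertion then follows from (\ref{eq_sign}).
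\end{proof}

\begin{prop}\label{prop_linked}
The group $\Gamma=\rho_t(\pi_1(\Gcal))$ satisfies \emph{(L1)} and \emph{(L2)}.
\end{prop}

\begin{proof}
Let $\Lambda=A\sqcup B$ be a partition into nonempty closed sets. The \emph{shadow} of a vertex of $\Tcal$ is the set of ends of the rays from $w_0$ that pass through it. Call a vertex \emph{mixed} if its shadow meets both $A$ and $B$. The root $w_0$ is mixed, and by compactness there are only finitely many mixed vertices. Take one at maximal distance from $w_0$. None of its children is mixed, so one child has its shadow in $A$ and another has its shadow in $B$.

\smallskip
\emph{$\bullet$ Case 1: the vertex is white.} These two shadows are $S_e^x\cup S_e^y$ and $S_f^x\cup S_f^y$, for two edges $e,f$ at this vertex. Hence $A$ and $B$ are linked by (\ref{eq_sign}).

\smallskip
\emph{$\bullet$ Case 2: the vertex is black.} Let $J_A$ (resp. $J_B$) be the set of numbers of the branches at this vertex that meet $A$ (resp. $B$). These two sets cover $\{1,2,3,4\}$, and each has at most three elements. So one of them, say $J_A$, has two or three elements. By Fact~\ref{fact_prime}, some $n\notin J_A$ distinguishes two elements $m,m'\in J_A$. Choose $u\in A\cap Z_m$ and $u'\in A\cap Z_{m'}$. Since $Z_n\subset B$, Lemma~\ref{lem_branches} shows that $A$ and $B$ are linked. This proves (L1).

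\smallskip
We turn to (L2). Two distinct points $p,q\in\Lambda$ lie in different branches at some black vertex. By Fact~\ref{fact_prime} and Lemma~\ref{lem_branches}, there is an edge $e$ such that one of $p,q$ lies in $S_e^x$ and the other in $S_e^y$. Let $f$ be another edge at the white endpoint of $e$. By (\ref{eq_sign}), the product $\omega(p,\cdot)\,\omega(q,\cdot)$ has a constant sign on $S_f^x$ and the opposite sign on $S_f^y$. It is therefore enough to show that $S_f^x$ and $S_f^y$ are linked.

Consider the branches at the black endpoint of $f$. One of the sets $S_f^x,S_f^y$ is a union $Z_m\cup Z_{m'}$, and the other is a single branch $Z_n$. The fourth number is that of $f$, and it does not distinguish $m$ and $m'$. By Fact~\ref{fact_prime}, the number $n$ does. Lemma~\ref{lem_branches} concludes the proof.
\end{proof}

\section{Proofs of the main results}\label{section_proofs}

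\subsection{Proof of Theorem~\ref{thm_A}}
Let $r\geq2$. Take a connected four-valent graph with $r-1$ vertices, loops being allowed. Color its vertices black and add a white vertex in the middle of each edge. The resulting graph $\Gcal$ has a fundamental group of rank $r$. By Propositions~\ref{prop_anosov} and~\ref{prop_linked}, Theorem~\ref{thm_C} applies to $\Gamma=\rho_t(\pi_1(\Gcal))$. This torsion-free group embeds in $\Sp(V)/\{\pm1\}\subset\PO(2,3)$, and $\Omega$ is a dense domain by Lemma~\ref{lem_irreducible}. This proves the first assertion. Since $\hat\Omega$ is connected, $\hat M=\hat\Omega/\Gamma$ is the connected orientation cover of $M$.

For the second assertion, let $\Gcal$ have one white vertex and $\ell$ black vertices. Index the edges by $i=0,\dots,4\ell-1$, so that $4a,\dots,4a+3$ are the edges numbered $1,\dots,4$ at the $a$-th black vertex. The group $\pi_1(\Gcal)$ is a free product of $\ell$ free groups of rank three. We use Example~\ref{ex_frames}, with $\zeta_i=\zeta^i$ and $\zeta=\exp(\pi\sqrt{-1}/4\ell)$.

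Let $R\in\Sp(V)$ be the multiplication by $\zeta^4$. We may choose the $h_i$ so that $h_{i+4}=Rh_i$ for $i<4\ell-4$. Since $R^\ell=-1$, one has
$$Rg_{ij}R^{-1}=g_{i+4,j+4},$$
with indices modulo $4\ell$. Thus $R$ normalizes $\Gamma$. It permutes the free factors cyclically, so it induces an automorphism of $\Gamma$ of order exactly $\ell$.

The complex line $L=\C\cdot(1,1+\sqrt2)$ is Lagrangian, and $R$ preserves it together with its orientation. It contains none of the $x_i,y_i$, so we may take the balls $U(x_i),U(y_i)$ disjoint from $\P(L)$. Then $L\in\Omega$ by (\ref{eq_position}). Hence $R$ induces an orientation-preserving diffeomorphism of $\hat M$ with a fixed point. Its $\ell$-th power is the identity, as $-1$ acts trivially on $\hat X$. The resulting automorphism of $\pi_1(\hat M)$ induces the conjugation by $R$ on the quotient $\Gamma$, so it has order exactly $\ell$.

By Theorem~\ref{thm_C}, the group $\pi_1(\hat M)$ is a cocompact lattice of $\operatorname{PSL}(2,\C)$. By Mostow rigidity, our automorphism is the conjugation by an element $\varphi\in\operatorname{PSL}(2,\C)$ of order $\ell$. The group generated by $\pi_1(\hat M)$ and $\varphi$ is a lattice commensurable with $\pi_1(\hat M)$. The invariant trace field of a lattice is a number field that contains the traces of the squares of its elements, and it depends only on the commensurability class \cite[Ch. 3]{MR}. Since the trace of $\varphi^2$ generates $\Q(\cos(2\pi/\ell))$, the invariant trace field of $\hat M$ contains $\cos(2\pi/\ell)$. Its degree tends to infinity with $\ell$, which gives infinitely many commensurability classes.\qed

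\begin{proof}[Proof of Corollary~\ref{cor_B}]
The geometry $\H^3$ is given by Theorem~\ref{thm_A}, and the other cases are classical. Closed flat Lorentzian manifolds realize $\R^3$, Nil and Sol \cite{FG}. Closed anti-de Sitter manifolds realize $\widetilde{\operatorname{SL}}(2,\R)$ \cite{KR}. The product of a timelike circle with a closed surface of curvature $\pm1$ is conformally flat, which gives $\S^2\times\R$ and $\H^2\times\R$. A spherical example would give a local diffeomorphism from $\S^3$ to the non-compact universal cover $\R\times\S^2$ of $\Ein^{1,2}$, which is impossible.

By a theorem of Liu and Sun \cite{LS}, any closed oriented hyperbolic 3-manifold has a finite cover with a degree one map to any given closed connected oriented 3-manifold. Applying it to $\hat M$ proves the last assertion.
\end{proof}

\subsection{Proof of Theorem~\ref{thm_D}}
A photon $\Delta_v$ lies in $\Omega$ exactly when the hyperplane $v^\perp$ avoids $\Lambda$. This is an open condition on $v$. The hyperplanes meeting a given set of diameter $\varepsilon$ form a set of measure $O(\varepsilon)$, so the condition holds for almost every $v$ by Proposition~\ref{prop_anosov}. The map sending a lightlike direction to its photon is a submersion, and a photon contained in $\Omega$ projects to a closed lightlike geodesic of $M$, regarded as an unparametrized curve. This proves the first assertion.

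Recall from \cite[Sect. 4]{Cha} that the Markowitz pseudodistance is continuous, that conformal maps do not increase it, and that it vanishes along any lightlike geodesic projectively parametrized by $\R$. In particular, $\delta_\Omega$ vanishes along each photon contained in $\Omega$. Any compact lightlike segment of $\Omega$ is a limit of segments of such photons, so its endpoints are at pseudodistance zero. Any two points of $\Omega$ are joined by a chain of lightlike segments. Hence $\delta_\Omega\equiv0$, and $\delta_M\equiv0$.\qed

\subsection{Proof of Theorem~\ref{thm_E}}
We replace $(V,\omega)$ by $\R^{2,3}$ with its symmetric form, still denoted $\omega$, and $\Sp(V)$ by $\operatorname{O}(2,3)$. The space $X$ of isotropic planes is now the space of photons $\RP^3$, and we let $\hat X=\S^3$. For a nonzero isotropic vector $u$, the set $\Delta_u$ of isotropic planes containing $u$ is a projective line of $X$, see \cite{Primer}. Again, $\Delta_u$ and $\Delta_v$ are disjoint exactly when $\omega(u,v)\neq0$.

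Section~\ref{section_criterion} uses only the orientability of $\hat X$ and the statements of Section~\ref{section_prelim}, which we now check. Lemma~\ref{lem_photons} holds because the complement of a projective line fibers over the pencil of planes containing it. The fibers are affine planes, and each disjoint line is a section. The proof of Lemma~\ref{lem_linking} applies to paths in the cone of nonzero isotropic vectors, which is connected. The facts on Anosov subgroups, including \cite[Thm. 8.6]{GW}, hold for $\operatorname{O}(2,3)$, with a limit set made of isotropic lines. The proof of Lemma~\ref{lem_dynamics} is unchanged. Hence Theorem~\ref{thm_C} holds in this setting.

For Section~\ref{section_construction}, write $\R^{2,3}=\R^{2,2}\oplus\R$, take the $e_\alpha$ in $\R^{2,2}$, and let $d(a,b)$ act trivially on the last summand. The skew-symmetry of $\omega$ was used only in Example~\ref{ex_frames}, so it remains to find bases satisfying (\ref{eq_frames}). Identify $\R^{2,2}$ with $\C^2$, endowed with the symmetric form $\omega(z,z')=\Im(\bar z_1z_2'-\bar z_2z_1')$. For distinct angles $\theta_i\in(0,\pi/2)$, let $\zeta_i=\exp(\sqrt{-1}\,\theta_i)$ and
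$$x_i=\zeta_i\,(\cos\theta_i,\sin\theta_i),\qquad y_i=\zeta_i\,(-\sin\theta_i,\cos\theta_i).$$
For real vectors $a,a'$, one has $\omega(\zeta a,\zeta'a')=\Im(\bar\zeta\zeta')\det(a,a')$. So $x_i$ and $y_i$ span an isotropic plane, and for $i\neq k$ one has
$$[x_i,y_i;x_k,y_k]=-\tan^2(\theta_k-\theta_i)<0.$$
Propositions~\ref{prop_anosov} and~\ref{prop_linked} therefore hold. We conclude with the graph of rank $r$ used in the first part of the proof of Theorem~\ref{thm_A}.\qed

\end{document}
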